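\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\tM}{\widetilde M}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dfc}{\operatorname{def}}

\begin{document}

\title[Matrices with a given characteristic polynomial]{Matrices with entries in a finite set and a given characteristic polynomial}
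\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 15B36; Secondary 05C50, 15A18, 60B20, 93B20}
\keywords{Bohemian matrices, nilpotent matrices, anticoncentration, cospectral graphs, Hautus test}

\begin{abstract}
Let $S$ be a finite set of at least two integers. We prove that, for every polynomial $f$, the proportion of $n\times n$ matrices with entries in $S$ that have characteristic polynomial $f$ is at most $\exp(-n^{9/8-o(1)})$. In particular this bounds the probability that a random matrix with entries in $\{-1,0,1\}$ is nilpotent, for which the earlier bounds were exponential in $n$. No single coefficient of the characteristic polynomial can account for such a saving. We also show that the random graph $G(n,1/2)$ has any prescribed spectrum with probability at most $\exp(-n^{6/5-o(1)})$. The proof shows that a large family of cospectral matrices would split into few orbits under integral similarities, and then bounds the norms of these similarities by a $\bar\partial$-argument. The expected bound $\exp(-cn^2)$ remains open.
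\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main theorem}
Fix a finite set $S\subset\ZZ$ with $|S|\ge2$, and write $\chi_M:=\det(\lambda-M)$. We study the numbers
\[
N_S(n,f):=\#\{M\in S^{n\times n}:\ \chi_M=f\},
\]
and especially the number $N_S(n,\lambda^n)$ of nilpotent matrices. In the language of \emph{Bohemian} matrices \cite{Chan}, $S$ is the \emph{population}, and counting the nilpotent members of a family is one of the basic problems of the subject. Blattner has recently solved it for two tridiagonal families \cite{BlattnerSkew,Blattner}, the second of which has population $\{-1,0,1\}$. Here we consider the family of all matrices.

If $0\in S$, the strictly upper triangular matrices show that a random $M\in S^{n\times n}$ is nilpotent with probability at least $|S|^{-n(n+1)/2}$. In the other direction, nilpotent matrices are singular, so the probability is at most $e^{-cn}$; see \cite{KKS,Tikhomirov,JSS,HSW} for this bound and its sharp forms. We know of no published bound that is smaller than exponential.

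There are two obstacles to improving it. An argument that conditions on all rows but one cannot give a bound below $|S|^{-n}$. An argument that uses only the determinant, or any other single coefficient of $\chi_M$, cannot give a bound below $e^{-O(n\log n)}$ uniformly in $f$, since the coefficient takes only $e^{O(n\log n)}$ values. Our main result passes both thresholds by a power of $n$ in the exponent.

\begin{theorem}[Anticoncentration]\label{thm:main}
For every $\varepsilon>0$ there is $n_0=n_0(S,\varepsilon)$ such that, for all $n\ge n_0$ and all $f\in\ZZ[\lambda]$,
\[
N_S(n,f)\le|S|^{n^2}\exp\bigl(-n^{9/8-\varepsilon}\bigr).
\]
\end{theorem}

\begin{corollary}[Nilpotent matrices]\label{cor:nil}
For every $\varepsilon>0$ and all large $n$, the number $N(n)$ of nilpotent $n\times n$ matrices with entries in $\{-1,0,1\}$ satisfies
\[
3^{n(n-1)/2}\le N(n)\le3^{n^2}\exp\bigl(-n^{9/8-\varepsilon}\bigr).
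\]
\end{corollary}

We expect the lower bound to be correct up to a factor $e^{o(n^2)}$, and we do not prove this. The uniformity of Theorem~\ref{thm:main} does, however, permit union bounds over large sets of polynomials, as in the following example.

\begin{corollary}[Eigenvalues of small degree]\label{cor:degree}
For every $\varepsilon>0$ and all large $n$, the probability that all eigenvalues of a uniformly random $M\in S^{n\times n}$ have degree at most $n^{1/8-\varepsilon}$ over $\QQ$ is at most $\exp(-n^{9/8-\varepsilon})$.
\end{corollary}

The method also applies to adjacency matrices of graphs, where it gives a larger exponent.

\begin{theorem}[Cospectral graphs]\label{thm:graphs}
For every $\varepsilon>0$ and all large $n$, any family of pairwise cospectral graphs on the vertex set $\{1,\dots,n\}$ has at most $2^{\binom n2}\exp(-n^{6/5-\varepsilon})$ members.
\end{theorem}

\subsection{Rigidity of similarities}
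Over $\FF_q$, a uniformly random matrix is nilpotent with probability exactly $q^{-n}$ \cite{FineHerstein}. The proof of Theorem~\ref{thm:main} must therefore use a feature of $\ZZ$ that finite fields lack. The one we use is that there are few integer matrices of small norm, and the next result supplies the norm bound. For $A\in\CC^{n\times n}$ and $B\in\CC^{n\times p}$ put
\[
\mu(A,B):=\inf\bigl\{(|(z-A)x|^2+|B^*x|^2)^{1/2}:\ z\in\CC,\ x\in\CC^n,\ |x|=1\bigr\}.
\]
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $A,A',\gamma\in\CC^{n\times n}$ and $B\in\CC^{n\times p}$ satisfy
\[
\gamma A=A'\gamma,\qquad\gamma B=B,\qquad B^*\gamma=B^*.
\]
If $\|A\|,\|B\|\le\Omega$ and $\mu(A^*,B),\,\mu(A',B)\ge\delta>0$, then
\[
\|\gamma\|_{\HS}\le200\,\sqrt p\;\Omega^2\,\|B\|\,\delta^{-3}.
\]
\end{theorem}

This bound is polynomial in $\Omega/\delta$ and does not involve $n$.

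\subsection{Overview of the proof}
Consider a family of matrices with the same minimal polynomial $g$. We select a block of entries with about $n^{1/4}$ rows and $k\approx n^{7/8}$ columns. Roughly speaking, the $a$-th column of the block is \emph{free} for a member $M$ if we can change it, along with the earlier columns of the block, and obtain another member $M+V$. Otherwise it is \emph{rigid}. A rigid column is largely determined by the other entries, so matrices with many rigid columns form a proportion at most $\exp(-n^{9/8-o(1)})$ of all matrices. The same holds for the rows of a transposed block.

Suppose instead that nearly all of these columns and rows are free. We record the corresponding perturbations $V$, which costs $o(n^2)$ bits. The equations $g(X+V)=0$ have a triangular structure, and near $M$ they almost determine $X$ up to similarities that fix a certain list $E$ of vectors on both sides. The remaining degrees of freedom are removed by recording a few entries of the matrices $E^\tp M^jE$ with $j$ small. By B\'ezout's inequality, the matrices in question then fall into $e^{o(n^2)}$ orbits.

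Finally, we include some random vectors in $E$. They force a similarity between two members of an orbit to be integral, and by Theorem~\ref{thm:rigid} they force it to have small norm. Each orbit thus contains only $e^{o(n^2)}$ members of the family.

\subsection{Relation to previous work}
For fixed $n$ and $S=\{-H,\dots,H\}$ with $H\to\infty$, the numbers $N_S(n,f)$ are studied in \cite{EMS,HOS,BGS}. That regime is opposite to ours. For fixed $S$, bounds smaller than exponential are known for events involving a large eigenspace, such as large corank \cite{HKSS} or, for graphs, integral spectrum \cite{CW}. These do not cover nilpotent matrices with few Jordan blocks, or polynomials with simple roots. The arguments of \cite{Blattner} rely on the three-term recurrence for tridiagonal determinants and are not used here.

Several of our tools are borrowed. The count of matrices with rigid columns is the Singleton argument of coding theory. Lemma~\ref{lem:real} is an infinitesimal form of Kalman's uniqueness theorem for minimal realisations \cite{Kalman}, and $\mu$ is the quantitative Hautus test, known as the distance to uncontrollability \cite{Hautus,Eising}. The idea that a similarity fixing a vector has denominators controlled by the Krylov lattice of that vector underlies the work of Wang and Xu \cite{WangXu} on generalised spectra. Xiang \cite{Xiang} has developed it to show that almost all graphs are determined by their generalised spectrum. Theorem~\ref{thm:graphs} has a weaker conclusion, but it concerns the ordinary spectrum and holds for every graph. Section~\ref{sec:prelim} uses Hal\'asz's method \cite{Halasz} and variants of known estimates for coranks modulo large primes \cite{NguyenWood} and for small singular values \cite{Nguyen}. We have not found Theorem~\ref{thm:rigid}, or the dichotomy described above, in the literature.

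\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Fix $0<\eta<1/100$. The letters $c,C$ denote positive constants depending only on $S$ and $\eta$, and $n$ is always large. We write $[n]:=\{1,\dots,n\}$ and $\one:=(1,\dots,1)^\tp$. Let $\kappa:=1/8$, and put
\begin{gather*}
k:=\lfloor n^{1-\kappa}\rfloor,\qquad m:=\lfloor n^{1-\kappa-\eta}\rfloor,\qquad t:=\lceil2n/k\rceil,\qquad r:=\lfloor n^{3/5}\rfloor,\\
L:=\lfloor n^{2\kappa-\eta}\rfloor,\qquad\rho:=4\lfloor n^{2\kappa-11\eta}\rfloor,\qquad D:=n^{1-\eta},\qquad b:=\rho m\asymp n^{1+\kappa-12\eta}.
\end{gather*}
We shall use the relations
\begin{equation}\label{eq:par}
n=o(b),\qquad b=o(r^2),\qquad tr=o(m),\qquad\rho r=o(D),\qquad L=o(m).
\end{equation}

Choose $s_0\in S$, and let $q$ be the greatest common divisor of the differences of elements of $S$. For $M\in S^{n\times n}$ put $\tM:=(M-s_0\one\one^\tp)/q$. When $M$ is uniformly random, the entries of $\tM$ are independent integers which, modulo any prime, take each value with probability at most $\alpha:=1-1/|S|$. Let $A$ be the matrix obtained from $\tM$ by subtracting this common mean from every entry, and let $\sigma^2>0$ be the variance of an entry.

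We need three standard facts.
\begin{enumerate}
\item[(a)] A vector over a field whose entries are independent, and take each value with probability at most $\alpha$, lies in a given affine subspace of codimension $s$ with probability at most $\alpha^s$ \cite{Odlyzko}.
\item[(b)] If $X$ is a column of $A$, if $w\in\CC^n$, and if $H\subset\CC^n$ is a fixed subspace of codimension at least $s$, then $\PP(\operatorname{dist}(X+w,H)\le\sigma\sqrt s/2)\le Ce^{-cs}$. Indeed, the distance is a convex $1$-Lipschitz function of $X$ with second moment at least $\sigma^2s$, so Talagrand's inequality \cite{Talagrand} applies.
\item[(c)] A matrix with at most $n$ rows and columns and with independent, centred, bounded entries has norm at most $C(\sqrt n+u)$ with probability at least $1-2e^{-u^2}$. If $U$ is uniform in $\{-1,0,1\}^{n\times p}$ and $W\subset\RR^n$ is a fixed subspace of dimension at most $cp$, then with probability at least $1-2e^{-cp}$ we have $|U^\tp x|\ge\sqrt p\,|x|/2$ for all $x\in W$. See \cite[Theorems~4.4.5 and~4.6.1]{Vershynin}.
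\end{enumerate}

\subsection{Typical matrices}
Put $\Omega:=C_0\sqrt b$ and $\tau:=c_0m/\sqrt n$, where $C_0$ is a large constant and $c_0:=\sigma/12$. We call $M\in S^{n\times n}$ \emph{typical} if both $M$ and $M^\tp$ have the following properties.
\begin{enumerate}
\item[(T1)] For every field $K$ and every $\theta\in K$, the kernel of $\theta-\tM$ over $K$ has dimension less than $r$.
\item[(T2)] For every $T\subset[n]$ with $|T|\le n/4$, the left kernel of the submatrix of $M$ with rows in $T$ and columns outside $T$ has dimension less than $\rho/2$.
\item[(T3)] The vectors $\tM^je_i$ with $0\le j\le t$ and $i\in[k]$ span a subspace of $\CC^n$ of codimension at most $m$.
\item[(T4)] We have $\|A\|\le\Omega$, and for every $z\in\CC$ fewer than $m$ singular values of $z-A$ are at most $\tau$.
\end{enumerate}

\begin{lemma}[Typicality]\label{lem:typical}
A uniformly random $M\in S^{n\times n}$ is typical with probability at least $1-e^{-cb}$.
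\end{lemma}

\begin{proof}
(T1). Suppose that the kernel has dimension at least $r$. Let $J$ index a basis of the row space of $\theta-\tM$, so that $|J|\le n-r$, and pick $i\notin J$. Then $\theta$ is a root of the principal minor $\Delta$ of $\lambda-\tM$ indexed by $J\cup\{i\}$, which is a monic polynomial in $\ZZ[\lambda]$. In characteristic zero, the rows in $J\cup\{i\}$ therefore leave at most $n$ possibilities for $\theta$.

Now suppose that (T1) holds in characteristic zero and that $K$ has characteristic $p$. Let $\pi\in\ZZ[\lambda]$ be a monic irreducible factor of $\Delta$ with $\pi(\theta)=0$, and let $\zeta\in\CC$ be a root of $\pi$. The rows in $J$ of $\zeta-\tM$ are independent, because a minor vanishing at $\zeta$ also vanishes at $\theta$. As $\zeta-\tM$ has rank greater than $|J|$, there is an $i'\notin J$ such that some maximal minor $\Delta'$ of the rows $J\cup\{i'\}$ of $\lambda-\tM$ is coprime to $\pi$. Since $\Delta'(\theta)=0$, the prime $p$ divides the resultant of $\pi$ and $\Delta'$, a non-zero integer of size $e^{O(n^2\log n)}$. Hence the rows in $J\cup\{i,i'\}$ leave only $e^{O(n)}$ possibilities for $p$ and $\theta\in\overline\FF_p$.

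In either case, condition on the rows just named and fix $\theta$. Each of the remaining rows, of which there are at least $r-2$, must lie in a known affine subspace of codimension at least $r$. By (a) and a union bound over all choices, (T1) fails with probability at most $e^{O(n)}\alpha^{r(r-2)}$.

(T2). If this fails for $T$, then some $\rho/2$ rows of the submatrix lie in the span of the others, which has codimension at least $n/2$. The total probability is at most $4^n\alpha^{\rho n/4}$.

(T3). Write $\tM=\left(\begin{smallmatrix}*&*\\Y&X\end{smallmatrix}\right)$ with $X$ of size $n-k$, and let $y_1,\dots,y_k$ be the columns of $Y$. The span in (T3) contains $e_1,\dots,e_k$ and the vectors $(0,X^jy_i)$ with $j<t$. It suffices to bound the codimension of the span of the $X^jy_i$ modulo $2$.

The proof of (T1) applies to $X$. We may thus condition on an $X$ for which $\dim\ker h(X)\le tr$ for all non-zero $h\in\FF_2[\lambda]$ of degree less than $t$. Let $H_i$ be the span modulo $2$ of the $X^jy_{i'}$ with $j<t$ and $i'\le i$. If $\dim H_i<\dim H_{i-1}+t$, then $h(X)y_i\in H_{i-1}$ for some such $h$. When $H_{i-1}$ has codimension at least $m$, this has conditional probability at most $2^t\alpha^{m-tr}$. The dimension can increase by $t$ at most $k/2$ times. So (T3) fails, given $X$, with probability at most $2^k(2^t\alpha^{m-tr})^{k/2}\le e^{-cmk}$.

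(T4). The bound on $\|A\|$ follows from (c), and it disposes of all $z$ with $|z|>2\Omega$. Fix $z$, and suppose that $|(z-A)x|\le2\tau|x|$ on a subspace of dimension $m$. Any subspace of dimension $d$ contains a unit vector with a coordinate of modulus at least $\sqrt{d/n}$. Hence we can choose in turn, for $s\le m/2$, an index $j_s$ and a vector $x$ of the subspace with
\[
x_{j_1}=\dots=x_{j_{s-1}}=0,\qquad x_{j_s}=1,\qquad|x|\le\sqrt{2n/m}.
\]
Thus column $j_s$ of $z-A$ lies within $2\tau\sqrt{2n/m}\le\sigma\sqrt m/4$ of the span of the columns outside $\{j_1,\dots,j_s\}$. For a fixed sequence of indices, expose the columns $j_s$ last and in decreasing order of $s$. By (b), each $s$ with $m/4\le s\le m/2$ contributes a factor $e^{-cm}$. The probability for this $z$ is therefore at most $n^me^{-cm^2}$. A union bound over a $\tau$-net of the disc $|z|\le2\Omega$ completes the proof of (T4).

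By \eqref{eq:par}, all these failure probabilities are at most $e^{-cb}$.
\end{proof}

\subsection{Defects}
Let $N$ be a rational matrix with minimal polynomial $g$, and let $v\in\QQ^n$. Let $g_v$ be the monic polynomial of least degree with $g_v(N)v=0$, and put
\[
h_v:=g/g_v,\qquad\dfc(N,v):=\dim\ker h_v(N).
\]
We write $dg_N$ for the differential at $N$ of the map $X\mapsto g(X)$. Note that $dg_N([\xi,N])=[\xi,g(N)]=0$ for every matrix $\xi$.

\begin{lemma}[Rank-one directions]\label{lem:defect}
The complex row vectors $\varphi$ with $dg_N(v\varphi)=0$ form a space of dimension at most $\dfc(N,v)$.
\end{lemma}

\begin{proof}
Apply the product rule to $g=g_vh_v$. The columns of $d(h_v)_N(v\varphi)$ are combinations of the vectors $N^iv$, so $g_v(N)$ annihilates them. With $e:=\deg g_v$ we obtain
\[
dg_N(v\varphi)=d(g_v)_N(v\varphi)\,h_v(N)=\sum_{i<e}N^iv\cdot\varphi\,q_i(N)\,h_v(N)
\]
for certain polynomials $q_i$ with $q_{e-1}=1$. The vectors $N^iv$ with $i<e$ are independent, so $\varphi h_v(N)=0$. If $e=0$, this holds trivially.
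\end{proof}

Call a set $\cL\subset[n]\setminus[k]$ of size $L$ \emph{good} for $M$ if, for every $a\in[k]$, at most $2^{-\rho}|S|^L$ vectors $y\in S^{\cL}$ satisfy
\[
\dfc(M,v)>D,\qquad\text{where }v:=\sum_{i\in\cL}(M_{ia}-y_i)\,e_i.
\]

\begin{lemma}[Good sets]\label{lem:good}
Every typical matrix has a good set.
\end{lemma}

\begin{proof}
Let $M$ be typical, with minimal polynomial $g$. Fix $a$, and choose $\cL$ and $y$ uniformly at random. By Markov's inequality and a union bound over $a$, it is enough to show that $\PP(\dfc(M,v)>D)\le4^{-\rho}$.

We first claim that, for every monic divisor $h\in\QQ[\lambda]$ of $g$ of degree at least $\rho$,
\begin{equation}\label{eq:halasz}
\PP(h\mid h_v)\le(Cn^{-5\eta})^{\rho/4}.
\end{equation}
Let $W$ be the rational row space of $(g/h)(M)$, so that $h\mid h_v$ precisely when $Wv=0$. We have $WM\subset W$, and the minimal polynomial of $M$ on $W$ is $h$. Thus $\dim W\ge\rho$.

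For $|T|\le n/4$, the subspace $W_T\subset W$ of vectors supported on $T$ has codimension greater than $\rho/4$. Otherwise $\{w\in W_T:wM\in W_T\}$ would have dimension at least $\rho/2$, contrary to (T2). A generic subspace $W_0\subset W$ of dimension $\rho/4$ meets every $W_T$ trivially, so each of its non-zero vectors has more than $n/4$ non-zero entries.

Draw the elements of $\cL$ one at a time, and use them to build successive disjoint sets of $\rho/4$ coordinates onto which $W_0$ projects isomorphically. Each draw increases the rank of $W_0$ on the set under construction with conditional probability at least $1/5$. Except with probability $e^{-cL}$, we therefore complete $R:=\lfloor L/3\rho\rfloor\asymp n^{10\eta}$ such sets $I_1,\dots,I_R$.

Fix such an $\cL$. Let $\omega_i\in\ZZ^{\rho/4}$ be the $i$-th column of an integer matrix whose rows are a basis of $W_0$, and let $\phi(u):=|S|^{-1}|\sum_{s\in S}e^{2\pi isu}|$. Fourier inversion on $(\RR/\ZZ)^{\rho/4}$ and H\"older's inequality give
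\[
\PP_y(W_0v=0)\le\int\prod_{j=1}^R\prod_{i\in I_j}\phi(\theta\cdot\omega_i)\,d\theta\le\Bigl(\int_0^1\phi^R\Bigr)^{\rho/4}\le(CR^{-1/2})^{\rho/4}.
\]
Here we used that $\theta\mapsto(\theta\cdot\omega_i)_{i\in I_j}$ preserves Haar measure. Since $\rho\log n=o(L)$, this proves \eqref{eq:halasz}.

Next give each prime power $\pi^j\mid g$ in $\QQ[\lambda]$, with $j\ge1$, the weight
\[
\dim\ker\pi^j(M)-\dim\ker\pi^{j-1}(M).
\]
The prime powers dividing a divisor $h$ of $g$ have total weight $\dim\ker h(M)$. This equals $n$ for $h=g$, and it is at most $r\deg h$ by (T1), since $M-q\tM$ has rank at most one. Independently of $v$, draw $\rho$ independent prime powers with probabilities proportional to their weights, and let $h$ be their least common multiple.

Suppose that $\dfc(M,v)>D$. A divisor of degree less than $\rho$ accounts for weight at most $\rho r\le D/2$. So at each draw, with conditional probability at least $D/2n$, the new prime power divides $h_v$ and also enlarges the least common multiple, if that still has degree less than $\rho$. Hence, with probability at least $(D/2n)^\rho$, we have $h\mid h_v$ and $\deg h\ge\rho$. Comparing with \eqref{eq:halasz},
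\[
\PP(\dfc(M,v)>D)\le(2n^\eta)^\rho\,(Cn^{-5\eta})^{\rho/4}\le4^{-\rho}.\qedhere
\]
\end{proof}

\subsection{Generating vectors}
Put $p:=C_1m$, where $C_1$ is a large integer constant.

\begin{lemma}[Random generators]\label{lem:ports}
For every typical $M$ there is a matrix $U\in\{-1,0,1\}^{n\times p}$ with the following properties.
\begin{enumerate}
\item[(i)] The columns of the matrices $\tM^jU$, $j\ge0$, generate the group $\ZZ^n$.
\item[(ii)] The matrix $B:=(m/n)U$ satisfies $\|B\|\le Cm/\sqrt n$ and $\mu(A,B),\,\mu(A^*,B)\ge cm^{3/2}/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that a uniformly random $U$ has both properties with probability $1-o(1)$.

(i) Over any field, a left eigenspace of $\tM$ has dimension less than $r=o(m)$, and a non-zero row vector annihilates a random column with probability at most $2/3$. So the probability that some non-zero vector of a given eigenspace annihilates $\lfloor p/2\rfloor$ given columns of $U$ is at most $e^{-cm}$.

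Apply this over $\CC$ to the first half of the columns. With probability $1-o(1)$ they generate a $\ZZ[\tM]$-submodule of finite index, since a non-zero annihilator would contain a left eigenvector. The index divides a non-zero minor of their Krylov matrix, so it is $e^{O(n^2\log n)}$. Now apply the same bound to the second half of the columns, for each of the $O(n^2\log n)$ primes dividing the index and each eigenvalue modulo that prime. This gives (i).

(ii) By (c) we may assume $\|U\|\le C\sqrt n$. Fix $z$, and let $W_z$ be spanned by the right singular vectors of $z-A$ with singular value at most $\tau$. Their real and imaginary parts span fewer than $2m$ dimensions. By (c), with probability $1-2e^{-cm}$ we have $|U^\tp x|\ge\sqrt m\,|x|$ on $W_z$. Write an arbitrary $x$ as $x_0+x_1$ with $x_0\in W_z$ and $x_1\perp W_z$. Then $|x_1|\le\tau^{-1}|(z-A)x|$ and $|x_0|\le m^{-1/2}(|U^\tp x|+C\sqrt n\,|x_1|)$. Hence
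\[
|x|\le Cnm^{-3/2}\bigl(|(z-A)x|+|B^*x|\bigr).
\]
A union bound over a net with $n^{O(1)}$ points extends this to $|z|\le2\Omega$, with a larger $C$. For $|z|>2\Omega$ it is trivial. The same argument applies to $A^*$.
\end{proof}

\begin{lemma}[Realisation]\label{lem:real}
Let $E$ be a matrix with column space $P\subset\CC^n$, and suppose that $\sum_{j\le t}M^jP=\sum_{j\le t}(M^\tp)^jP=\CC^n$. If the differentials at $M$ of the maps $X\mapsto E^\tp X^jE$, $1\le j\le2t+1$, all vanish on $Z$, then $Z=[\xi,M]$ for some $\xi$ with $\xi E=0$ and $E^\tp\xi=0$.
\end{lemma}

\begin{proof}
Work over $\CC[\epsilon]/(\epsilon^2)$, and put $M':=M+\epsilon Z$. Let $K$ be the block row $(M^jE)_{0\le j\le t}$ and $O$ the block column $(E^\tp M^j)_{0\le j\le t}$. Define $K'$ and $O'$ likewise from $M'$. By hypothesis $OK=O'K'$ and $OMK=O'M'K'$. Moreover $K$ has a right inverse $K^+$, and $O'$ has a left inverse.

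Put $\gamma:=K'K^+=I+\epsilon\xi$. Then $O'\gamma=O$, so $O'\gamma K=O'K'$ and therefore $\gamma K=K'$. It follows that $O'M'\gamma K=OMK=O'\gamma MK$, so $M'\gamma=\gamma M$. This says that $Z=[\xi,M]$. The first blocks of $\gamma K=K'$ and $O'\gamma=O$ give the other two assertions.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:rigid}}
For $z\in\CC$ let $Q:=(z-A\ \ B)$, a matrix of size $n\times(n+p)$, and let $H:=QQ^*$. By hypothesis $H\ge\delta^2I$. The matrix
\[
F:=Q^*H^{-1}=\begin{pmatrix}\Phi\\ \Psi\end{pmatrix},\qquad\Phi=(z-A)^*H^{-1},
\]
is a right inverse of $Q$ and is smooth in $z$. With $\bar\partial:=\partial/\partial\bar z$ we have $\bar\partial Q=0$, and hence
\[
\bar\partial F=(I-Q^*H^{-1}Q)\begin{pmatrix}I\\0\end{pmatrix}H^{-1}.
\]
The first factor is the orthogonal projection onto $\ker Q$, which has dimension $p$. Thus
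\[
(z-A)\,\bar\partial\Phi+B\,\bar\partial\Psi=0\qquad\text{and}\qquad\|\bar\partial F\|_{\HS}\le\sqrt p\,\delta^{-2}.
\]
The matrix $X:=\gamma\,\bar\partial\Phi$ therefore satisfies $(z-A')X=-B\,\bar\partial\Psi$ and $B^*X=B^*\,\bar\partial\Phi$. Applying $\mu(A',B)\ge\delta$ to each column of $X$, we get
\begin{equation}\label{eq:X}
\|X\|_{\HS}\le\delta^{-1}\|B\|\,\|\bar\partial F\|_{\HS}\le\sqrt p\,\|B\|\,\delta^{-3}.
\end{equation}

On the circle $|z|=10\Omega$ we have $\|H/|z|^2-I\|\le0.22$. Hence $z\Phi=(I-A/z)^*(H/|z|^2)^{-1}$ is within $1/2$ of $I$ in operator norm. So is its mean $\Theta$ over the circle, and thus $\|\Theta^{-1}\|\le2$. By Stokes' theorem,
\[
\gamma\Theta=\frac1{2\pi i}\oint_{|z|=10\Omega}\gamma\Phi\,dz=\frac1\pi\iint_{|z|\le10\Omega}X\,dx\,dy.
\]
The theorem now follows from \eqref{eq:X}.\qed

\subsection{Rigid matrices}
Fix a monic polynomial $g$ and two sets $\cL,\cL'$. Let $\cF=\cF(g,\cL,\cL')$ be the set of typical $M$ with minimal polynomial $g$ such that $\cL$ is good for $M$ and $\cL'$ is good for $M^\tp$.

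For $M\in\cF$, we call $a\in[k]$ a \emph{free column} if there is an $N\in\cF$ such that $V:=N-M$ is supported on $\cL\times[a]$ and
\[
\dfc(N,Ve_a)\le D.
\]
We then call $V$ a \emph{witness} for $a$. The other elements of $[k]$ are \emph{rigid columns}. Free rows, their witnesses and rigid rows are defined by transposition, using $M^\tp\in\cF(g,\cL',\cL)$. We call $M$ \emph{flexible} if it has fewer than $m$ rigid columns and fewer than $m$ rigid rows.

\begin{proposition}\label{prop:rigid}
At most $2^{k+1-b}|S|^{n^2}$ matrices in $\cF$ are not flexible.
\end{proposition}

\begin{proof}
Fix a set of $m$ elements of $[k]$. We count the $M\in\cF$ for which they are all rigid columns. Reveal the entries outside $\cL\times[k]$, and then the columns of this block in the order $k,k-1,\dots,1$.

On reaching a column $a$ of the fixed set, choose some $N\in\cF$ that agrees with the entries revealed so far. The choice depends only on those entries. Since $a$ is rigid for $M$, we have $\dfc(N,(N-M)e_a)>D$. Since $\cL$ is good for $N$, this leaves at most $2^{-\rho}|S|^L$ possibilities for the column. The count is thus at most $2^{-\rho m}|S|^{n^2}$. There are at most $2^k$ choices of the set, and rows are treated in the same way.
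\end{proof}

\subsection{Flexible matrices}

\begin{proposition}\label{prop:flex}
At most $\exp(O(n^{2-\eta}\log n))$ matrices in $\cF$ are flexible.
\end{proposition}

\begin{proof}
We attach a short record to each flexible $M$, and then bound the number of matrices with a given record.

\emph{Step 1: witnesses and generators.} Record the free columns and rows, and one witness for each. There are $\exp(O(Lk^2))=\exp(O(n^{2-\eta}))$ possibilities.

Record also a matrix $U$ as in Lemma~\ref{lem:ports}, and a set $I$ of at most $2m$ indices such that the $e_i$ with $i\in I$ complete the spans in (T3), for both $M$ and $M^\tp$, to $\CC^n$. There are $e^{O(nm)}$ possibilities.

Let $E_0$ be the matrix whose columns are $\one$, the columns of $U$, and the $e_i$ with $i\in\cL\cup\cL'\cup I$. Let $E$ be obtained from it by adjoining $e_1,\dots,e_k$. Their column spaces $P_0\subset P$ have dimensions $O(m)$ and $O(k)$. Both contain $\one$, so the Krylov spaces that they generate under $M$ and under $\tM$ agree at every depth. Thus $\CC[M]P_0=\CC^n$, and $E$ satisfies the hypothesis of Lemma~\ref{lem:real}.

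Put
\[
G:=\{\gamma\in\mathrm{GL}_n(\CC):\gamma E=E,\ E^\tp\gamma=E^\tp\},\qquad\fg:=\{\xi:\xi E=0,\ E^\tp\xi=0\},
\]
and define $\fg_0\supset\fg$ in the same way from $E_0$. As $E$ is real, $G\cong\mathrm{GL}_{n-\dim P}(\CC)$ is connected, with Lie algebra $\fg$. As $\CC[M]P_0=\CC^n$, the map $\xi\mapsto[\xi,M]$ is injective on $\fg_0$. Consequently $[\fg_0,M]$ has codimension $O(nm)$ in $\CC^{n\times n}$. Likewise the orbit of $M$ under conjugation by $G$ has tangent space $[\fg,M]$ at $M$, and it has codimension $\nu=O(nk)$.

Every witness $V$ satisfies $\gamma V=V\gamma=V$ for $\gamma\in G$. So the whole orbit satisfies the equations
\begin{alignat}{2}
g(X+V)&=0&\qquad&\text{for every recorded witness }V,\label{eq:wit}\\
E^\tp X^jE&=E^\tp M^jE&&\text{for }1\le j\le2t+1.\label{eq:markov}
\end{alignat}

\emph{Step 2: the witness equations almost determine the orbit.} Let $\cT\supset[\fg,M]$ be the common kernel of the differentials at $M$ of the equations \eqref{eq:wit}. We claim that
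\begin{equation}\label{eq:excess}
\dim\cT-\dim\fg=O(nm+kD).
\end{equation}
Put $\fh:=\{\xi\in\fg_0:[\xi,M]\in\cT\}$, so that $\dim\cT\le\dim\fh+O(nm)$. For $0\le a\le k$ let $\fh_a$ consist of the $\xi\in\fh$ whose first $a$ rows vanish.

Let $a$ be a free column with witness $V$, let $N:=M+V$ and $v:=Ve_a$, and let $\xi\in\fh_{a-1}$ have $a$-th row $\varphi$. Since $V$ is supported on $\cL\times[a]$, we have $\xi V=0$ and $V\xi=v\varphi$. Hence $[\xi,M]=[\xi,N]+v\varphi$, and
\[
0=dg_N([\xi,M])=dg_N(v\varphi).
\]
By Lemma~\ref{lem:defect}, $\dim\fh_{a-1}/\fh_a\le D$. If $a$ is rigid, we use the trivial bound $n$ instead. So $\fh_k$ has codimension at most $kD+mn$ in $\fh$. The transposed argument with the row witnesses shows that the elements of $\fh_k$ whose first $k$ columns vanish have codimension at most $kD+mn$ in $\fh_k$. These elements lie in $\fg$, which proves \eqref{eq:excess}.

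\emph{Step 3: counting orbits.} By Lemma~\ref{lem:real}, the differentials of the equations \eqref{eq:markov} have common kernel $[\fg,M]$. We can therefore select $\nu$ scalar equations from \eqref{eq:wit} and \eqref{eq:markov} whose differentials at $M$ are independent. Taking as many as possible from \eqref{eq:wit}, we need only $O(nm+kD)$ from \eqref{eq:markov}, by \eqref{eq:excess}.

Record the selection, for which there are $e^{O(nk\log n)}$ possibilities. Record also the right-hand sides of the selected equations from \eqref{eq:markov}. Each is an integer of size $e^{O(t\log n)}$, so the number of possibilities is
\[
\exp\bigl(O((nm+kD)\,t\log n)\bigr)=\exp\bigl(O(n^{2-\eta}\log n)\bigr).
\]

The record now specifies an algebraic set in $\CC^{n\times n}$, defined by $\nu$ equations of degree at most $n$. It contains the orbit of $M$, and at $M$ it is smooth of codimension $\nu$. The orbit is irreducible and has the same codimension, so it is dense in the unique irreducible component through $M$. By B\'ezout's inequality \cite{Heintz}, there are at most $n^\nu$ components, and we record which one contains $M$. Two constructible dense subsets of an irreducible variety intersect. Hence any two flexible matrices with the same record are conjugate under $G$. In total there are $\exp(O(n^{2-\eta}\log n))$ records.

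\emph{Step 4: counting within an orbit.} Let $M$ and $M'=\gamma M\gamma^{-1}$ have the same record, where $\gamma\in G$. As $\gamma$ commutes with $\one\one^\tp$, we have $\gamma\tM=\tM'\gamma$ and $\gamma A=A'\gamma$. In particular $\gamma\tM^jU=(\tM')^jU$ is an integer matrix for every $j$. By Lemma~\ref{lem:ports}(i), so is $\gamma$.

The matrix $U$ is part of the record, so Lemma~\ref{lem:ports}(ii) holds with the same $B$ for $M$ and $M'$. Theorem~\ref{thm:rigid} gives
\[
\|\gamma\|_{\HS}^2\le C\,m\cdot b^2\cdot\frac{m^2}n\cdot\frac{n^6}{m^9}=C\,\frac{b^2n^5}{m^6}=O(n^{2-18\eta}),
\]
where the last step uses $\kappa=1/8$. There are at most $(2n^2+1)^T$ integer matrices with $\|\gamma\|_{\HS}^2\le T$. So at most $\exp(O(n^{2-18\eta}\log n))$ matrices share a record, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
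By Lemma~\ref{lem:good}, every typical $M$ with $\chi_M=f$ belongs to some $\cF(g,\cL,\cL')$ with $g\mid f$. There are at most $2^nn^{2L}=e^{o(b)}$ such triples. Lemma~\ref{lem:typical} and Propositions~\ref{prop:rigid} and~\ref{prop:flex} give
\[
\frac{N_S(n,f)}{|S|^{n^2}}\le e^{-cb}+e^{o(b)}\Bigl(2^{k+1-b}+|S|^{-n^2}e^{o(n^2)}\Bigr)\le e^{-c'b}
\]
for some $c'>0$, uniformly in $f$. As $b\asymp n^{9/8-12\eta}$, it remains to take $\eta<\varepsilon/12$.
\end{proof}

Corollary~\ref{cor:nil} is the case $f=\lambda^n$, together with the count of strictly upper triangular matrices.

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Put $d:=n^{1/8-\varepsilon}$. Every eigenvalue has modulus $O(n)$, and there are at most $(Cn)^{e^2}$ monic integer polynomials of degree $e\le n$ whose roots are of this size. So at most $2^n(Cn)^{dn}=\exp(O(n^{9/8-\varepsilon}\log n))$ characteristic polynomials have all their irreducible factors of degree at most $d$. Apply Theorem~\ref{thm:main}, with $\varepsilon/2$, to each of them.
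\end{proof}

\section{Cospectral graphs}\label{sec:graphs}

The value $\kappa=1/8$ was needed only in Step~4. For graphs that step becomes simpler, and we can take $\kappa:=1/5-\eta$. The relations \eqref{eq:par} still hold, and now $b\asymp n^{6/5-13\eta}$.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $M=\tM$ be the adjacency matrix of $G(n,1/2)$, and call it typical if it satisfies (T1)--(T3). We go through the earlier argument and give the changes.

\emph{Typicality.} In the proof of (T1), the principal submatrix of $\theta-M$ indexed by $J$ is invertible, because the matrix is symmetric and its rows in $J$ are a basis of the row space. The exposed rows and $\theta$ therefore determine all remaining entries. So (T1) fails with probability at most $e^{O(n)}2^{-\binom{r-2}2}$. The proofs of (T2) and (T3) are unchanged, since the off-diagonal blocks used there have independent entries, and $Y$ is independent of $X$. Lemmas~\ref{lem:good} and~\ref{lem:ports}(i) use only (T1) and (T2), so they continue to hold.

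\emph{Rigid matrices.} Take $\cL'=\cL$, and let $\cF$ consist of adjacency matrices. A witness for $a$ is now supported on $(\cL\times[a])\cup([a]\times\cL)$, and is otherwise defined as before. There is no separate notion of a free row. Since $\cL$ is disjoint from $[k]$, the entries in $\cL\times[k]$ correspond to distinct pairs of vertices. The proof of Proposition~\ref{prop:rigid} then shows that at most a proportion $2^{k-b}$ of all graphs lie in $\cF$ and have $m$ or more rigid columns.

\emph{Flexible matrices.} Work in the space of complex symmetric matrices. Replace $G$ by $G\cap\mathrm{SO}_n(\CC)$, which is connected, and replace $\fg$ and $\fg_0$ by their subspaces of skew-symmetric matrices. The codimensions in Step~1 are again $O(nm)$ and $O(nk)$.

In Step~2, let $\xi\in\fh_{a-1}$ and $x:=\xi e_a$. Then $[\xi,V]=xv^\tp+vx^\tp$, so that $dg_N(xv^\tp+vx^\tp)=0$. Now $N$ is real symmetric and $g$ is squarefree. Let $\Pi$ be the projection onto the eigenspace of $N$ for an eigenvalue $\theta$. Since $\Pi\,dg_N(Z)\,\Pi=g'(\theta)\,\Pi Z\Pi$, we obtain
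\[
(\Pi x)(\Pi v)^\tp+(\Pi v)(\Pi x)^\tp=0.
\]
Hence $\Pi x=0$ whenever $\Pi v\ne0$. This means that $x\in\ker h_v(N)$, so again $\dim\fh_{a-1}/\fh_a\le D$. By skew-symmetry $\fh_k\subset\fg$, and \eqref{eq:excess} follows.

In Step~3, if $Z=[\xi,M]$ is symmetric and $\xi$ is as in Lemma~\ref{lem:real}, then also $Z=[-\xi^\tp,M]$. By the injectivity noted in Step~1, $\xi$ is skew-symmetric, and the rest of Step~3 is unchanged.

In Step~4, the matrix $\gamma$ is integral and orthogonal, so it is one of the $2^nn!$ signed permutation matrices. There are thus $e^{o(n^2)}$ flexible matrices in $\cF$. Summing over $g$ and $\cL$ as before, we find that a given spectrum has probability at most $e^{-cb}$. Take $\eta<\varepsilon/13$.
\end{proof}

\section{Some questions}
\begin{enumerate}
\item Is $\max_fN_S(n,f)\le|S|^{n^2/2+o(n^2)}$? Even a bound $|S|^{(1-c)n^2}$ for nilpotent matrices would be of great interest. We have not optimised the exponents $9/8$ and $6/5$. However, our scheme records about $k$ witnesses in a block of at least $b$ and at most $k^2$ entries. It therefore needs $kb\le n^2$ and $b\le k^2$, and cannot pass $4/3$ without a further idea.
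\item What is the order of magnitude of the logarithm of the probability of nilpotency for upper Hessenberg matrices with unit subdiagonal, the family studied in \cite{Chan}?
\item Does Theorem~\ref{thm:main} hold for every finite population $S\subset\CC$ with at least two elements?
\end{enumerate}

\end{document}
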